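\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eo}{e^{\rm ord}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\rank}{rank}
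\newcommand{\smallmat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\begin{document}

\title[Simple zeros and $p$-adic heights in Hida families]{Simple zeros and non-vanishing of $p$-adic heights\\in Hida families with an Eisenstein point of weight zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Greenberg conjectured that the two-variable $p$-adic $L$-function of a Hida family vanishes along the central line to the least order allowed by its sign. For each prime $p\geq5$ we consider infinitely many Hida families without complex multiplication, namely those of prime tame level that meet an Eisenstein family in weight zero. We prove the conjecture for all their quadratic twists of one parity and of conductor prime to the level and to $p$. This covers every imaginary quadratic twist, of conductor prime to $55$, of the $5$-adic family through $X_0(11)$. When the sign is $-1$, it follows that the cyclotomic $p$-adic height is non-degenerate for all but finitely many members of even weight. We also treat twists by Dirichlet characters and ring class characters of any order. No member of the family is assumed to have small analytic rank: the non-vanishing comes from the Baker--Brumer theorem, applied in weight zero.
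\end{abstract}

\subjclass[2020]{11F33, 11F67, 11G40, 11R23}
\keywords{Hida families, $p$-adic $L$-functions, $p$-adic heights, Heegner points, Selmer groups}
\maketitle

\section{Introduction}

Fix a prime $p\geq5$, a prime $N\neq p$ and a power $\kappa=\omega^a$ of the Teichm\"uller character such that
\[ \kappa^2\neq1,\qquad \nu:=\kappa(N)\in\{\pm1\}. \]
Consider the $q$-series
\[ E_0:=\sum_{n\geq1}\Big(\sum_{d\mid n,\;p\nmid d}\kappa^2(d)d^{-1}\Big)\bigl(q^n-q^{Nn}\bigr). \]
It is an ordinary $p$-adic Eisenstein series of weight zero without constant term, and it lies on exactly one cuspidal Hida family $f_\infty\in\cR[\![q]\!]$ of tame level $\Gamma_0(N)$ (Theorem \ref{family}). This family is new at $N$, so it has no complex multiplication. For a given $p$ one may take $\kappa=\omega$ and any $N\equiv\pm1\pmod p$. For a given $N$ one may take any $p\equiv1\pmod 4$ modulo which $N$ is a nonzero square, and $\kappa$ of order $4$. The choice $(N,p,\kappa)=(11,5,\omega)$ gives the family through the elliptic curve $X_0(11)$.

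For an arithmetic prime $\p$ of $\cR$ of even weight $k_\p$, let $f_\p^\dagger$ be the self-dual twist of the member $f_\p$ of the family, and let $V_\p^\dagger$ be its self-dual Galois representation. For a Dirichlet character $\chi$, let $\cL_\chi$ be the two-variable $p$-adic $L$-function of Mazur--Kitagawa and Greenberg--Stevens, which interpolates the cyclotomic $p$-adic $L$-functions $L_p(f_\p^\dagger\otimes\chi,s)$. If $\chi^2=1$, a conjecture of Greenberg (\cite{Gr}) predicts that the order of vanishing of $\cL_\chi$ along the central line $s=k/2$ is $0$ or $1$, according to the sign of the functional equation. When the sign is $-1$ this says more than that the big Heegner points of \cite{Ho1} are non-torsion. It says that their $p$-adic heights are nonzero, which is a generic form of Schneider's conjecture.

The theorems of Howard (\cite{Ho2}), Longo--Vigni (\cite{LV}) and Vigni (\cite{Vi}) start from one member of analytic rank at most one and spread this property through the family. They do not bound the order of vanishing of $\cL_\chi$ when the sign is $-1$. Our main result bounds it, and needs no such member.

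\begin{theorem} \label{intro1}
Let $\chi$ be a primitive Dirichlet character of conductor prime to $Np$ such that $\kappa\chi$ is even.
\begin{itemize}
\item[(a)] If $\kappa\chi(N)\neq1$ then $\cL_\chi$ is not identically zero on the central line. Hence $L(f_\p^\dagger\otimes\chi,k_\p/2)\neq0$ for all but finitely many arithmetic primes $\p$ of even weight.
\item[(b)] If $\kappa\chi(N)=1$ then $\cL_\chi$ vanishes to order at most one along the central line. If moreover $\chi^2=1$ then the order is exactly one, and $L_p(f_\p^\dagger\otimes\chi,s)$ has a simple zero at $s=k_\p/2$ for all but finitely many such $\p$.
\end{itemize}
In particular, Greenberg's conjecture holds for $f_\infty\otimes\chi$ whenever $\chi^2=1$.
\end{theorem}

In the quadratic case of (b) we deduce that, for all but finitely many $\p$, the Bloch--Kato group $H^1_f(\Q,V_\p^\dagger\otimes\chi)$ is a line spanned by a Heegner class of nonzero $p$-adic height (Corollary \ref{heights}). For the family through $X_0(11)$ this settles the $p$-adic order of vanishing over every imaginary quadratic field of discriminant prime to $55$ (Corollary \ref{eleven}). Our second result concerns dihedral twists.

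\begin{theorem} \label{intro2}
Let $K$ be an imaginary quadratic field in which $N$ and $p$ split, and let $\mathfrak N$ be a prime of $K$ above $N$. Let $\xi\neq1$ be a ring class character of $K$ of conductor prime to $Np$ with $\xi(\mathfrak N)\neq\nu$. Then the Rankin--Selberg $L$-function $L_K(f_\p^\dagger,\xi,s)$ has a simple zero at $s=1$ for all but finitely many arithmetic primes $\p$ of weight $2$.
\end{theorem}

Finally, Theorem \ref{selmer} bounds the rank of Nekov\'a\v{r}'s Selmer group of a general Artin twist of the family, assuming Leopoldt's conjecture for one number field. That assumption is a theorem for the twists above.

We do not prove Greenberg's conjecture for general Hida families. The families $f_\infty$ are residually reducible, so they fall outside the standing hypotheses of \cite{Ho1} and \cite{LV}. Even for them we obtain no simple zeros of $\cL_\chi$ when $\kappa\chi$ is odd, and nothing on complex derivatives in weight greater than $2$.

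Non-vanishing of cyclotomic heights is known for elliptic curves with complex multiplication, by Bertrand (\cite{Be}), and generically in CM families, by Burungale--Disegni (\cite{BuD}). Without complex multiplication it is known generically in certain families through a split multiplicative elliptic curve of analytic rank one (\cite{Ve}, \cite[\S1.5]{Di}). In residually reducible families one can use Eisenstein congruences modulo $p$, following Greenberg--Vatsal (\cite{GV}) and Kriz--Li (\cite{KL}), but this requires a Bernoulli number depending on $\chi$ to be a $p$-adic unit. As far as we know, Theorem \ref{intro1}(b) is the first result for non-CM families that applies to all twists satisfying given local conditions.

The idea is to replace the congruence modulo $p$ by the congruence modulo the prime $\q$ of $\cR$ corresponding to $E_0$. The residue field of $\q$ has characteristic zero. The Bernoulli numbers are then replaced by Kubota--Leopoldt values at $s=1$, and these never vanish, by Brumer's theorem (\cite{Br}). Section \ref{kernel} constructs a two-variable family of cusp forms whose weight zero fibre is
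\[ -\tfrac14\,L_p(1+s,\kappa\chi)\,L_p(1-s,\kappa\bar\chi)\,\bigl(1-\kappa\chi(N)\langle N\rangle^{-s}\bigr)\,E_0. \]
Section \ref{smooth} shows that only one Hida family can account for this fibre, and Section \ref{central} identifies the coefficient of that family with $\cL_\chi$. In Section \ref{heegner} the logarithms of Heegner points degenerate at $\q$ to logarithms of elliptic units. Section \ref{low} deals with Selmer groups and heights.

Several ingredients are borrowed. Crossings of cuspidal and Eisenstein families are studied, with a view to $\mu$-invariants, by Bella\"iche--Pollack (\cite{BP}) and, when they are caused by an Euler factor as they are here, by Pollack--Wake (\cite{PW}). Our kernel is a variant of that of Kohnen--Zagier (\cite{KZ}), and the use of products of Eisenstein families follows \cite{DDP}. The smoothness argument is modelled on \cite{BC1}. A factorization into Kubota--Leopoldt functions at critical Eisenstein points is due to Bella\"iche--Dasgupta (\cite{BD}). Section \ref{heegner} combines the method of \cite{BDP} with a form of Katz's $p$-adic Kronecker limit formula; related degenerations of Heegner classes appear in \cite{Kr} and \cite{LR}.
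\vskip 2mm
\noindent\emph{Convention.} Algebraic, $p$-adic and complex numbers are compared through fixed embeddings $\bar\Q\hookrightarrow\bar\Q_p\hookrightarrow\C$. Frobenius elements are arithmetic, $\epsilon$ is the $p$-adic cyclotomic character, and $\log_pp=0$.

\section{Hida families and their $p$-adic $L$-functions}

\subsection{Families}

Let $L$ be a finite extension of $\Q_p$ with ring of integers $\cO$. We enlarge $L$ when convenient; by the uniqueness in Theorem \ref{family}, this does not change $f_\infty$. Put $\Lambda:=\cO[\![1+p\Z_p]\!]$. For $x\in\Z_p^\times$ we write $\langle x\rangle^r$ for the group-like element attached to $\langle x\rangle=x/\omega(x)$, so that elements of $\Lambda$ are functions of $r\in\Z_p$. Define
\[ \Theta(x):=\kappa(x)\langle x\rangle^r,\qquad \cW:=\{r\in\Z\mid r\geq2,\ r\equiv a\!\!\pmod{p-1}\}. \]
Thus $\Theta(x)=x^r$ for $r\in\cW$. The weight is $2r$. We also view $\Theta$ as a Galois character through $\epsilon$.

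Let $\mathbb S\subset\Lambda[\![q]\!]$ be the module of ordinary $\Lambda$-adic cusp forms of tame level $\Gamma_0(N)$ and weight character $\Theta^2$. Set
\[ \mathbf G:=\tfrac12L_p(1-2r,\kappa^2)+\sum_{n\geq1}\Big(\sum_{d\mid n,\;p\nmid d}\Theta(d)^2d^{-1}\Big)q^n,\qquad \mathbf E:=\mathbf G(q)-\langle N\rangle^r\mathbf G(q^N), \]
and $\mathbb M:=\mathbb S+\Lambda\mathbf G(q)+\Lambda\mathbf G(q^N)$. The constant term $c_E\in\Lambda$ of $\mathbf E$ vanishes at $r=0$ and at no point of $\cW$. The value of $\mathbf E$ at $r=0$ is $E_0$.

Let $\h$ be the $\Lambda$-algebra of endomorphisms of $\mathbb S$ generated by $U_p$ and the $T_\ell$ for $\ell\nmid Np$. We use the following standard facts (\cite{Hi1}, \cite[Ch.~7]{Hi2}, \cite{Wi}).
\begin{enumerate}
\item[(H1)] The module $\mathbb S$ is free of finite rank. For $r\in\cW$ the specializations of $\mathbb S$ and $\mathbb M$ span the ordinary parts of $S_{2r}(\Gamma_0(Np))$ and $M_{2r}(\Gamma_0(Np))$. The ring $\h$ is reduced, and its minimal primes correspond to the conjugacy classes of primitive families of tame level $1$ or $N$.
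\item[(H2)] A primitive family carries a continuous, absolutely irreducible two-dimensional Galois representation $\rho$ over its field of fractions, unramified outside $Np$, with
\[ \det\rho=\epsilon,\qquad\tr\rho({\rm Frob}_\ell)=\ell\,\Theta(\ell)^{-1}T_\ell. \]
A decomposition group $D_p$ acts on some line by $\Theta\mu^{-1}$, where $\mu$ is unramified and $\mu({\rm Frob}_p)=U_p$.
\item[(H3)] If the tame level is $1$ then $\rho$ is unramified at $N$. If it is $N$ then there is a sign $\eta$ such that the $N$-th Fourier coefficient of the family is $\eta\Theta(N)N^{-1}$ and every lift of ${\rm Frob}_N$ has trace $\eta(N+1)$.
\end{enumerate}

\subsection{$p$-adic $L$-functions}

If $A$ is a finite $\Lambda$-algebra, we regard elements of $A[\![S]\!]$ as functions of a second variable $s$ by putting $1+S=(1+p)^s$. For $\Phi\in A[\![S]\!]$ and $n\geq0$ define
\[ \Phi^{[n]}:=\frac{\partial^n\Phi}{\partial s^n}\Big|_{s=r}\in A. \]
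The \emph{order of $\Phi$ along the central line} is the least $n$ such that $\Phi^{[n]}\neq0$.

Consider a primitive family of tame level $N$, with coefficients in the integral closure $\cR$ of $\Lambda$ in its field of fractions $\cK$. At an arithmetic prime $\p$ of even weight $k$ the character $\Theta$ becomes $x^{k/2}\vartheta_\p(x)$ with $\vartheta_\p$ of finite order. We let $f_\p^\dagger$ be the newform, of trivial character, attached to $f_\p\otimes\vartheta_\p^{-1}$.

Let $\chi$ be a primitive Dirichlet character of conductor $D$ prime to $Np$, with Gauss sum $\g(\chi)$. Write $L_p(f_\p^\dagger\otimes\chi,s)$ for the branch of the $p$-adic $L$-function of $f_\p$, in the sense of \cite{MTT}, whose value at $s=k/2$ interpolates $L(f_\p^\dagger\otimes\chi,k/2)$. By \cite{GS} and \cite{Ki} there is an element $\cL_\chi\in\cR[\![S]\!]$ such that $\cL_\chi(r+t)$ specializes at $\p$ to a constant multiple of $L_p(f_\p^\dagger\otimes\chi,k/2+t)$, the constant being nonzero for all but finitely many $\p$. This statement requires no hypothesis on the residual representation.

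If $\p$ lies above $r\in\cW$ then $g:=f_\p^\dagger$ has level $N$. For $0<m<2r$ with $m\equiv a\pmod{p-1}$ the interpolation formula reads
\begin{equation} \label{interp}
\cL_\chi(\p,m)=\Omega_\p\Big(1-\frac{\chi(p)p^{2r-m-1}}{a_p(f_\p)}\Big)\Big(1-\frac{\bar\chi(p)p^{m-1}}{a_p(f_\p)}\Big)L^*(g,\chi,m),
\end{equation}
where
\[ L^*(g,\chi,m):=\frac{(m-1)!\,D^m}{(-2\pi i)^m\,\g(\chi)}\,L(g,\chi,m). \]
Here $\Omega_\p$ is independent of $m$ and is nonzero for almost all $\p$. Taking $m$ in the region of absolute convergence shows that $\cL_\chi\neq0$.

\section{Products of Eisenstein series} \label{kernel}

In this section $\chi$ is primitive of conductor $D$ prime to $Np$, and $\kappa\chi$ is even. Put $n_\chi:=1$ if $\kappa\chi(N)=1$ and $n_\chi:=0$ otherwise. A pair of integers $(r,m)$ is called \emph{admissible} if
\[ r\equiv m\equiv a\pmod{p-1},\qquad 3\leq l<m,\qquad\text{where } l:=2r-m. \]
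Then $l\equiv a\pmod{p-1}$ and $\chi(-1)=(-1)^l=(-1)^m$. The admissible pairs with $l$ larger than any given bound are dense in $\Z_p^2$.

\subsection{The Rankin--Selberg kernel}

Let $G_{l,\chi}\in M_l(\Gamma_0(D),\chi)$ be the Eisenstein series
\begin{equation} \label{eis}
\begin{split}
G_{l,\chi}(z)&:=\tfrac12L(1-l,\chi)+\sum_{n\geq1}\sum_{d\mid n}\chi(d)d^{l-1}q^n\\
&\phantom{:}=\frac{(l-1)!\,D^l}{2(-2\pi i)^l\g(\bar\chi)}\sum_{(c,d)\neq(0,0)}\frac{\bar\chi(d)}{(cDz+d)^l},
\end{split}
\end{equation}
and let $G^*_{l,\chi}(z):=G_{l,\chi}(z)-\chi(p)p^{l-1}G_{l,\chi}(pz)$. Choose representatives $\gamma$ for $\Gamma_0(NDp)\backslash\Gamma_0(Np)$. They also represent $\Gamma_0(ND)\backslash\Gamma_0(N)$. For an admissible pair define
\[ P_{r,m}:=\sum_\gamma\Big(G_{l,\chi}(z)G_{m,\bar\chi}(Nz)-\kappa\chi(N)N^{r-m}G_{l,\chi}(Nz)G_{m,\bar\chi}(z)\Big)\Big|_{2r}\gamma\in M_{2r}(\Gamma_0(N)). \]
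Define $P^*_{r,m}\in M_{2r}(\Gamma_0(Np))$ in the same way, with $G^*$ in place of $G$. Let $W_N$ be the Atkin--Lehner involution at $N$.

\begin{lemma} \label{AL}
The forms $P_{r,m}$ and $P^*_{r,m}$ lie in the $(-\nu)$-eigenspace of $W_N$.
\end{lemma}

\begin{proof} Choose integers with $Nx-Dpy=1$. The matrix $W=\smallmat{Nx}y{NDp}N$ induces $W_N$ on all four groups above, so it commutes with the traces. We have
\[ W=\smallmat xy{Dp}N\smallmat N001,\qquad\smallmat N001W=N\smallmat{Nx}y{Dp}1. \]
Therefore
\[ \bigl(G_{l,\chi}(z)G_{m,\bar\chi}(Nz)\bigr)\big|_{2r}W=\chi(N)N^{(l-m)/2}G_{l,\chi}(Nz)G_{m,\bar\chi}(z). \]
As $(l-m)/2=r-m$, we obtain $P_{r,m}=Y-\nu\,Y|W_N$, where $Y$ is the trace of $G_{l,\chi}(z)G_{m,\bar\chi}(Nz)$. The same computation applies to $G^*$. \end{proof}

\begin{proposition} \label{rankin}
Let $g\in S_{2r}(\Gamma_0(N))$ be a newform with $g|W_N=-\nu g$. There is a constant $c_g$, independent of $m$, such that the Petersson product $\langle P_{r,m},g\rangle$ equals $c_gL^*(g,\chi,m)$ whenever $(r,m)$ is admissible.
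\end{proposition}

\begin{proof} By the previous proof, $\langle P_{r,m},g\rangle$ is twice the Petersson integral of $G_{l,\chi}(z)G_{m,\bar\chi}(Nz)$ against $g$ over $\Gamma_0(ND)$. In the lattice sum \eqref{eis} for $G_{m,\bar\chi}(Nz)$ we separate the terms with $N\mid d$. This gives
\[ G_{m,\bar\chi}(Nz)=\frac{\chi(N)}{N^m}G_{m,\bar\chi}(z)+\frac{(m-1)!\,D^m}{(-2\pi i)^m\g(\chi)}L^{(N)}(m,\chi)\sum_{\smallmat **cd\in\Gamma_\infty\backslash\Gamma_0(ND)}\frac{\chi(d)}{(cz+d)^m}, \]
where $L^{(N)}$ omits the Euler factor at $N$. The product $G_{l,\chi}G_{m,\bar\chi}$ has level $D$, so its trace has level $1$ and is orthogonal to $g$. Unfolding, the integral of $G_{l,\chi}$ times the last sum against $g$ equals
\[ \frac{(2r-2)!}{(4\pi)^{2r-1}}\sum_{n\geq1}\frac{a_n(g)\sum_{d\mid n}\chi(d)d^{l-1}}{n^{2r-1}}=\frac{(2r-2)!}{(4\pi)^{2r-1}}\cdot\frac{L(g,2r-1)L(g,\chi,m)}{L^{(N)}(m,\chi)}. \]
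The series converge absolutely because $m\geq r+1$. So we may take $c_g=2(2r-2)!(4\pi)^{1-2r}L(g,2r-1)$. \end{proof}

\subsection{Interpolation}

\begin{proposition} \label{two-var}
There is a series $\mathbf P\in\Lambda[\![S]\!][\![q]\!]$ such that, for every admissible pair,
\[ \mathbf P(r,m)=P^*_{r,m}\equiv P_{r,m}\pmod{p^{l-1}}. \]
Its constant term is
\[ c_P=\tfrac14L_p(1-2r+s,\kappa\chi)\,L_p(1-s,\kappa\bar\chi)\,\bigl(1-\kappa\chi(N)\langle N\rangle^{r-s}\bigr). \]
\end{proposition}

\begin{proof} Let $\gamma=\smallmat**cd\in{\rm SL}_2(\Z)$. By \eqref{eis} and the Lipschitz formula, the non-constant part of $G_{l,\chi}|_l\gamma$ is
\begin{equation} \label{cusp-exp}
\frac1{\g(\bar\chi)}\sum_{u\bmod D}\bar\chi(u)\sum_{\substack{j\geq1\\j\equiv uc\ (D)}}\ \sum_{t\geq1}t^{l-1}e^{2\pi i\,udt/D}q^{jt/D}.
\end{equation}
The constant term is $\frac12\chi(d)L(1-l,\chi)$ if $D\mid c$, and $0$ otherwise.

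Suppose that $\gamma\in\Gamma_0(p)$. Then $G_{l,\chi}(pz)|_l\gamma=(G_{l,\chi}|_l\gamma')(pz)$, where $\gamma'$ has bottom row $(c/p,d)$. Replacing $u$ by $pu$ in \eqref{cusp-exp} for $\gamma'$, we see that the non-constant part of $G^*_{l,\chi}|_l\gamma$ is obtained from \eqref{cusp-exp} by deleting the terms with $p\mid t$. Its constant term is $\frac12\chi(d)L_p(1-l,\kappa\chi)$ if $D\mid c$, and $0$ otherwise.

Now $t^{l-1}=\kappa(t)t^{-1}\langle t\rangle^{2r-m}$ for $p\nmid t$, and $\g(\bar\chi)$ is a $p$-adic unit. Moreover $L_p(s,\kappa\chi)$ is an integral Iwasawa function, because $\kappa\chi$ is non-trivial and tamely ramified at $p$. Hence the coefficients of $G^*_{l,\chi}|_l\gamma$ are the values at $(r,m)$ of elements of $\Lambda[\![S]\!]$, and they agree modulo $p^{l-1}$ with those of $G_{l,\chi}|_l\gamma$. The same is true for $G^*_{m,\bar\chi}$. For $\gamma\in\Gamma_0(Np)$ it is also true for the two series evaluated at $Nz$, by conjugating $\gamma$ as above. Since $N^{r-m}=\langle N\rangle^{r-m}$, multiplying out and summing over $\gamma$ defines $\mathbf P$. Fractional powers of $q$ cancel at all admissible pairs, hence identically. Only the trivial coset contributes to the constant term. \end{proof}

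Let $\eo=\lim U_p^{n!}$ be the ordinary projector. The sequence $U_p^{n!}\mathbf P$ converges at every admissible pair. These pairs are dense and $\Lambda[\![S]\!]$ is compact, so the sequence converges coefficientwise to a series $\eo\mathbf P$, which has constant term $c_P$. Define
\[ \mathbf C:=c_E\cdot\eo\mathbf P-c_P\cdot\mathbf E\in\Lambda[\![S]\!][\![q]\!]. \]

\subsection{The fibre in weight zero}

\begin{proposition} \label{fibre}
Put $n=n_\chi$. The series $\mathbf C^{[n]}\in\Lambda[\![q]\!]$ belongs to $\mathbb S\otimes_\Lambda\Frac(\Lambda)$, and its value at $r=0$ is a nonzero multiple of $E_0$.
\end{proposition}

\begin{proof} Let $(r,m)$ be admissible. The ordinary Eisenstein subspace of $M_{2r}(\Gamma_0(Np))$ is spanned by the specializations of $\mathbf G(q)$ and $\mathbf G(q^N)$. Since $\nu N^r=\langle N\rangle^r$, its $(-\nu)$-eigenspace for $W_N$ is spanned by $\mathbf E(r)$, which has nonzero constant term. The form $\mathbf C(r,m)$ is ordinary, has $W_N$-eigenvalue $-\nu$ by Lemma \ref{AL}, and has no constant term. It is therefore a cusp form.

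Let $F_1,\dots,F_d$ be a basis of $\mathbb S$, and choose $d$ Fourier coefficients for which the corresponding minor $\Delta\in\Lambda$ is nonzero. By Cramer's rule there are $\phi_i\in\Lambda[\![S]\!]$ such that these coefficients of $\Delta\mathbf C-\sum\phi_iF_i$ vanish. By (H1) this series vanishes at every admissible pair with $\Delta(r)\neq0$, so it is zero. Thus $\Delta\mathbf C^{[n]}=\sum\phi_i^{[n]}F_i$.

Since $c_E(0)=0$, the value of $\mathbf C^{[n]}$ at $r=0$ is $-c_P^{[n]}(0)E_0$. By Proposition \ref{two-var},
\[ c_P^{[n]}(0)=\tfrac14L_p(1,\kappa\chi)L_p(1,\kappa\bar\chi)\cdot\begin{cases}1-\kappa\chi(N)&\text{if $n=0$,}\\\log_pN&\text{if $n=1$.}\end{cases} \]
For every non-trivial even Dirichlet character $\psi$ one has $L_p(1,\psi)\neq0$, by Leopoldt's formula and Brumer's theorem (\cite[Ch.~5]{Wa}). Hence $c_P^{[n]}(0)\neq0$. \end{proof}

\section{The Hida family through $E_0$} \label{smooth}

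The series $E_0$ is an eigenvector for $U_p$ and for the $T_\ell$ with $\ell\nmid Np$, with eigenvalues $1$ and $1+\kappa^2(\ell)\ell^{-1}$. Apply Proposition \ref{fibre} to any character $\chi$ as in Section \ref{kernel}. It shows that a Hecke operator which kills $\mathbb S$ also kills $E_0$. These eigenvalues therefore define a homomorphism $\h\to\cO$ lying over $r=0$. Let $\q$ be its kernel.

Write $G$ for the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$. We identify a character of $G$ with the $L$-line on which it acts.

\begin{lemma} \label{cohom}
\begin{itemize}
\item[(a)] The space $H^1(G,\kappa^2\epsilon^{-1})$ has dimension $1$.
\item[(b)] The kernel of $H^1(G,\kappa^{-2}\epsilon)\to H^1(D_p,\kappa^{-2}\epsilon)$ has dimension at most $1$, and its nonzero elements are ramified at $N$.
\end{itemize}
\end{lemma}

\begin{proof} By Soul\'e's theorem (\cite{So}), $H^2(G,\kappa^{-2}\epsilon^2)=0$. The character is even and non-trivial, so the Euler characteristic formula gives $H^1(G,\kappa^{-2}\epsilon^2)=0$. Moreover $\kappa^{-2}\epsilon^2$ is non-trivial on $D_N$ and on $D_p$. Poitou--Tate duality now yields $H^2(G,\kappa^2\epsilon^{-1})=0$. Since $\kappa^2\epsilon^{-1}$ is odd, the Euler characteristic formula proves (a).

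By Kummer theory, $H^1(G,\kappa^{-2}\epsilon)$ is the $\kappa^2$-eigenspace of $\Z[\boldsymbol\mu_p,1/Np]^\times\otimes L$. The character $\kappa^2$ is even, non-trivial, and trivial on $D_N$. So this eigenspace has dimension $2$, and the classes unramified at $N$ form the line coming from $\Z[\boldsymbol\mu_p]^\times$. Leopoldt's conjecture holds for $\Q(\boldsymbol\mu_p)$ by \cite{Br}, so this line injects into $H^1(D_p,\kappa^{-2}\epsilon)$. This proves (b). \end{proof}

\begin{theorem} \label{family}
The localization $R:=\h_\q$ is a discrete valuation ring. The unique primitive family $f_\infty$ through $\q$ has tame level $N$ and sign $\eta=\nu$, and its specialization at $\q$ is $E_0$.
\end{theorem}

\begin{proof} The ring $R$ is reduced and one-dimensional, with residue field $L$. Let $\m$ be its maximal ideal. By (H2) there is a representation $\rho=(x_{ij})$ of $G$ over its total ring of fractions, with $\tr\rho\equiv\kappa+\kappa^{-1}\epsilon\pmod\m$. Choose $\sigma_0$ in the inertia group at $p$ with $\kappa^2(\sigma_0)\neq\epsilon(\sigma_0)$. Choose a basis in which $\rho(\sigma_0)$ is diagonal and $D_p$ acts on the first vector by $\Theta\mu^{-1}$. In particular $x_{21}$ vanishes on $D_p$.

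The eigenvalues of $\rho(\sigma_0)$ are distinct modulo $\m$. We can therefore solve for $x_{11}(\sigma)$ and $x_{22}(\sigma)$ in terms of $\tr\rho(\sigma)$ and $\tr\rho(\sigma\sigma_0)$. It follows that these entries lie in $R$ and that
\[ x_{11}\equiv\kappa,\qquad x_{22}\equiv\kappa^{-1}\epsilon\pmod\m. \]
Let $B$ and $C$ be the $R$-modules generated by the values of $x_{12}$ and $x_{21}$. They are finitely generated, and faithful by irreducibility. The relation $x_{12}(\sigma)x_{21}(\sigma')=x_{11}(\sigma\sigma')-x_{11}(\sigma)x_{11}(\sigma')$ shows that $J:=BC$ is an ideal contained in $\m$. As usual (\cite[\S1.5]{BC2}), composing $x_{12}/x_{22}$ or $x_{21}/x_{11}$ with a linear form gives a continuous cocycle, whence maps
\[ \Hom_R(B,L)\longrightarrow H^1(G,\kappa^2\epsilon^{-1}),\qquad\Hom_R(C,L)\longrightarrow H^1(G,\kappa^{-2}\epsilon). \]
They are injective, because a coboundary that vanishes at $\sigma_0$ is zero. The image of the second consists of classes trivial on $D_p$. By Lemma \ref{cohom} and Nakayama's lemma, $B$ and $C$ are cyclic. Hence $J$ is generated by one element, which is not a zero divisor.

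The same construction applies to the quotient of $R$ by a minimal prime. If the corresponding family had tame level $1$, we would obtain a nonzero class in $H^1(G,\kappa^{-2}\epsilon)$ that is trivial on $D_p$ and unramified at $N$, contrary to Lemma \ref{cohom}(b). So all families through $\q$ have tame level $N$. Reducing (H3) modulo $\m$ shows that they all have $\eta=\nu$.

We claim that $J=\m$. The ring $R/J$ is a finite-dimensional $L$-algebra, and $x_{11}\Theta^{-1}$ is a continuous character $G\to1+\m/J$ which is unramified at $p$. By the Kronecker--Weber theorem it factors through $\Z_N^\times$, so it is trivial. Thus $x_{11}\equiv\Theta$ and $x_{22}\equiv\epsilon\Theta^{-1}$ modulo $J$. It follows that $U_p\equiv1$ and $T_\ell\equiv1+\Theta(\ell)^2\ell^{-1}$, so $R/J$ is a quotient of the localization of $\Lambda$ at $r=0$. Comparing traces at a lift of ${\rm Frob}_N$ gives
\[ 0\equiv\langle N\rangle^r+N\langle N\rangle^{-r}-(N+1)=\bigl(\langle N\rangle^r-1\bigr)\bigl(1-N\langle N\rangle^{-r}\bigr)\pmod J. \]
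The first factor is a uniformizer at $r=0$ and the second is a unit. Hence $R/J=L$, as claimed.

Thus $R$ is a discrete valuation ring. Finally, the $N$-th coefficient $\langle N\rangle^rN^{-1}$ of $f_\infty$ specializes to $N^{-1}$, which is the $U_N$-eigenvalue of $E_0$. So $f_\infty$ specializes to $E_0$. \end{proof}

From now on $\cR$ and $\cK$ are attached to $f_\infty$. We also write $\q$ for the unique prime of $\cR$ above $\q$, so that $\cR_\q=R$. If $\p$ lies above $r\in\cW$ then $a_N(f_\p^\dagger)=\nu N^{r-1}$, and so $f_\p^\dagger|W_N=-\nu f_\p^\dagger$.

\section{Vanishing along the central line} \label{central}

Let $\chi$ be as in Section \ref{kernel}, and put $n=n_\chi$. The operators $T_\ell$ act semisimply on the finite-dimensional space $\mathbb M\otimes_\Lambda\cK\subset\cK[\![q]\!]$, and $f_\infty$ spans its own eigenspace. So this space carries a linear form $\lambda$ with
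\[ \lambda(f_\infty)\neq0,\qquad\lambda\circ T_\ell=a_\ell(f_\infty)\lambda\quad(\ell\nmid Np). \]
After scaling, $\lambda$ is a finite $\cR$-linear combination of Fourier coefficients. We use such an expression to define $\lambda$ on all $q$-series, and set
\[ \Phi:=\lambda(\eo\mathbf P)\in\cR[\![S]\!]. \]

\begin{proposition} \label{Phi}
$\Phi^{[n]}\neq0$.
\end{proposition}

\begin{proof} As $\lambda(\mathbf E)=0$, we have $\lambda(\mathbf C^{[n]})=c_E\Phi^{[n]}$. Suppose this is zero. By Proposition \ref{fibre} we can expand $\mathbf C^{[n]}$ in cuspidal eigenfamilies, and $f_\infty$ does not occur. Its conjugates do not occur either, because $\mathbf C^{[n]}$ has coefficients in $\Lambda$.

By Theorem \ref{family}, the prime $\q$ contains only one minimal prime of $\h$. So there is a $t\in\h\smallsetminus\q$ lying in all the other minimal primes, and then $t\mathbf C^{[n]}=0$. Setting $r=0$ and using Proposition \ref{fibre} again, we get $tE_0=0$. This contradicts $t\notin\q$. \end{proof}

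\begin{proposition} \label{proportional}
The identity $\Phi(s)\cL_\chi(s')=\Phi(s')\cL_\chi(s)$ holds in $\cR[\![S,S']\!]$.
\end{proposition}

\begin{proof} Let $\Psi$ be the difference of the two sides. Fix $M\geq1$, and let $(r,m)$ and $(r,m')$ be admissible with $2r-m>M$ and $2r-m'>M$. Let $\p$ lie above $r$, and put $g=f_\p^\dagger$. By (H1), the linear form $\lambda_\p\circ\eo$ on $M_{2r}(\Gamma_0(N))$ is an eigenvector for the $T_\ell$ with the eigenvalues of $g$, or is zero. By multiplicity one it is a multiple of $\langle\,\cdot\,,g\rangle$. By Proposition \ref{rankin}, the numbers
\[ u_m:=\lambda_\p(\eo P_{r,m}),\qquad v_m:=\Omega_\p L^*(g,\chi,m) \]
therefore satisfy $u_mv_{m'}=u_{m'}v_m$.

The projector $\eo$ preserves congruences of $q$-expansions, so $u_m\equiv\Phi(\p,m)\pmod{p^M}$ by Proposition \ref{two-var}. Both Euler factors in \eqref{interp} are congruent to $1$ modulo $p^M$, so $v_m\equiv\cL_\chi(\p,m)\pmod{p^M}$. The same holds for $m'$. All these numbers are integral, and we conclude that $\Psi(\p,m,m')\equiv0\pmod{p^M}$.

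Hence the norm of $\Psi$ to $\Lambda[\![S,S']\!]$ takes a value divisible by $p^M$ at $(r,m,m')$. For every $M$ such triples are dense in $\Z_p^3$, so the norm is zero. Since $\cR[\![S,S']\!]$ is a domain, $\Psi=0$. \end{proof}

\begin{proof}[Proof of Theorem \ref{intro1}] As $\cL_\chi\neq0$, there is an $s'\in\Z_p$ such that $\cL_\chi(s')\neq0$ in $\cR$. By Propositions \ref{proportional} and \ref{Phi},
\[ \Phi(s')\,\cL_\chi^{[n]}=\cL_\chi(s')\,\Phi^{[n]}\neq0. \]
Thus $\cL_\chi^{[n]}\neq0$, and the order of $\cL_\chi$ along the central line is at most $n$.

Suppose that $\chi^2=1$ and that $\p$ lies above $r\in\cW$. The root number of $f_\p^\dagger\otimes\chi$ is
\[ (-1)^r\chi(-N)(-\nu)=-\kappa\chi(N). \]
If $n=1$ then \eqref{interp} shows that $\cL_\chi^{[0]}$ vanishes at all these primes, so $\cL_\chi^{[0]}=0$. The assertions on individual members follow because a nonzero element of $\cR$ lies in only finitely many arithmetic primes. \end{proof}

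\section{Heegner points and elliptic units} \label{heegner}

Let $K$, $\mathfrak N$ and $\xi$ be as in Theorem \ref{intro2}. Let $c$ be the conductor of $\xi$, let $H$ be the ring class field of conductor $c$, and put $\mathcal G:=\Gal(H/K)$. Let $\wp$ be the prime of $K$ above $p$ determined by our embedding. For $b\geq0$, a fixed elliptic curve with complex multiplication by the order of conductor $c$, together with its $\mathfrak N\wp^b$-torsion, defines a Heegner point in $X_0(Np^b)(H)$. We write $y$ for any of these points and for their images in lower level. For a function $F$ defined at the conjugates of $y$, put
\[ F[\xi]:=\sum_{\sigma\in\mathcal G}\xi(\sigma)F(y^\sigma). \]
Since $\xi\neq1$, adding a constant to $F$ does not change $F[\xi]$.

\subsection{Primitives on the ordinary locus}

For $M\in\{1,N\}$ let $\mathcal X_M$ be the ordinary locus of $X_0(M)$, and let $\mathcal Y_M\subset\mathcal X_M$ be the complement of the cuspidal residue discs. Both are affinoids with irreducible good reduction. The canonical subgroup embeds them in $X_0(Mp^b)$, and all the points $y^\sigma$ lie in $\mathcal Y_M$. The functions on $\mathcal X_M$ are the $p$-adic modular forms of weight $0$ (\cite{Katz}). For a function $\Psi$ we write $\Psi(U_px)$ for the sum of its values over the divisor $U_px$.

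\begin{lemma} \label{primitive}
Let $F$ be a function on $\mathcal X_M$ with $a_n(F)=0$ whenever $p\mid n$. Let $\Psi$ be a function on $\mathcal Y_M(\bar\Q_p)$, analytic on each residue disc, such that $d\Psi=dF$ and $\Psi(U_px)$ is independent of $x$. Then $F-\Psi$ is constant.
\end{lemma}

\begin{proof} The difference $h=F-\Psi$ is constant on each residue disc. The $q$-expansion shows that $F(U_px)=0$, so $h(U_px)$ is independent of $x$. The $p$ points of $U_px$ all lie in the unique residue disc that Frobenius maps to the disc of $x$. Hence $h(U_px)$ is $p$ times the value of $h$ on that disc. Every residue disc occurs in this way. \end{proof}

Consider the series
\[ \mathbf F:=\sum_{p\nmid n}a_n(f_\infty)\Theta(n)^{-1}q^n\in\cR[\![q]\!]. \]
At a prime $\p$ above $r\in\cW$ it is the limit of $(q\,d/dq)^{(p-1)p^j-r}f_\p^\dagger$ as $j\to\infty$, so it is a function on $\mathcal X_N$. Let $V\subset\cO[\![q]\!]$ be the ring of integral functions on $\mathcal X_N$. It is $p$-adically closed and saturated, by the $q$-expansion principle. If $I$ is a finite intersection of primes above $\cW$ then $\cR/I$ is free over $\cO$, so $\mathbf F\bmod I$ lies in $V\otimes_\cO\cR/I$. Every open ideal of $\cR$ contains such an $I$, by compactness. It follows that each specialization $\mathbf F_x$ at a $\bar\Q_p$-point $x$ of $\cR$ is a function on $\mathcal X_N$. It also follows that there is an element $\mathcal Z_\xi\in\cR$ with
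\[ \mathcal Z_\xi(x)=\mathbf F_x[\xi]\qquad\text{for all }x. \]

\begin{proposition} \label{weight-two}
Let $\p$ have weight $2$ and satisfy $\vartheta_\p^2\neq1$. If $\mathcal Z_\xi(\p)\neq0$ then $L_K(f_\p^\dagger,\xi,s)$ has a simple zero at $s=1$.
\end{proposition}

\begin{proof} The newform $g=f_\p^\dagger$ has level $Np^b$ for some $b\geq2$, and $a_p(g)=0$. So $d\mathbf F_\p$ is the differential $\omega_g=g\,dq/q$. Let $\log_g$ be the logarithm of $J_0(Np^b)$ along $\omega_g$, and put $\Psi(x):=\log_g([x]-[\infty])$. On every open disc of the curve, $\Psi$ is an analytic primitive of $\omega_g$ (\cite[\S3]{KRZ}). Since $U_pg=0$, the function $\Psi(U_px)$ is constant. By Lemma \ref{primitive}, $\Psi[\xi]=\mathcal Z_\xi(\p)\neq0$.

Hence the $g$-isotypic component of $\sum_\sigma([y^\sigma]-[\infty])\otimes\xi(\sigma)$ is nonzero. All primes dividing $Np^b$ split in $K$ and are prime to $c$. Under these conditions the sign of $L_K(g,\xi,s)$ is $-1$, and the Gross--Zagier formula \cite[Theorem 1.1]{CST} expresses $L'_K(g,\xi,1)$ as a nonzero multiple of the N\'eron--Tate height of that component. \end{proof}

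\subsection{Non-vanishing in weight zero}

\begin{proposition} \label{weight-zero}
$\mathcal Z_\xi(\q)\neq0$.
\end{proposition}

\begin{proof} By Theorem \ref{family},
\[ \mathbf F_\q=F_0(q)-\nu F_0(q^N),\qquad F_0:=\sum_{d,t\geq1}\kappa(d)\kappa^{-1}(t)\,d^{-1}q^{dt}, \]
where the characters are extended by zero. The series $F_0$ is a function on $\mathcal X_1$, by the argument used for $\mathbf F$, applied to $\mathbf G$. Dividing by the $\mathfrak N$-torsion translates the points $y^\sigma$ by the class of $\mathfrak N$. So $\mathcal Z_\xi(\q)=(1-\nu\xi(\mathfrak N)^{\pm1})F_0[\xi]$, and it suffices to show that $F_0[\xi]\neq0$.

We have $dF_0=\mathcal E\,dq/q$, where $\mathcal E=\sum\kappa(d)\kappa^{-1}(t)\,t\,q^{dt}$ is an Eisenstein series of weight $2$ on $\Gamma_0(p^2)$. By the Manin--Drinfeld theorem we can write
\[ \mathcal E\,dq/q=\sum_ic_i\,du_i/u_i \]
with $c_i\in\bar\Q$ and modular units $u_i$ on $X_0(p^2)$ defined over $\bar\Q$. Let $u_i'(x)$ be the product of the values of $u_i$ over $U_px$. Since $U_p\mathcal E=0$, the element $\sum c_i\otimes u_i'$ has trivial divisor, so it is constant. Thus Lemma \ref{primitive} applies to $\Psi=\sum c_i\log_pu_i$, and gives
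\[ F_0[\xi]=(1\otimes\log_p)(u),\qquad u:=\sum_{i,\sigma}c_i\xi(\sigma)\otimes u_i(y^\sigma)\in\bar\Q\otimes_\Z\bar\Q^\times. \]
By the Baker--Brumer theorem (\cite{Br}), the kernel of $1\otimes\log_p$ is $\bar\Q\otimes p$. Each $u_i$ is a unit on $\mathcal Y_1$, so its absolute value there is constant. Hence $u$ has $p$-adic valuation zero, and it is enough to prove that $u\neq0$. We do this at the archimedean place.

Consider the $\Gamma_0(p^2)$-invariant Eisenstein series
\[ \mathcal A(z,s):=\sum_{(j,t)\in\Z^2,\;p\nmid jt}\kappa(jt)\frac{{\rm Im}(z)^s}{|jpz+t|^{2s}}. \]
It is holomorphic at $s=1$ because $\kappa\neq1$. The derivative $\partial_z\mathcal A(z,1)$ is $1/2i$ times the series $\sum\kappa(jt)(jpz+t)^{-2}$ summed by Hecke's method, which is a nonzero multiple of $\mathcal E$. So for some constant $c'\neq0$ the invariant function $\mathcal A(z,1)-c'\sum c_i\log|u_i(z)|$ is antiholomorphic. It has moderate growth, hence it is constant. Therefore
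\[ \mathcal A(\cdot,1)[\xi]=c'\,(1\otimes\log|\cdot|)(u). \]

Let $d_K$ be the discriminant of $K$. A point $y^\sigma$ on $X_0(p^2)$ is represented by a root $z$ of a primitive form $[A,B,C]$ of discriminant $d_Kc^2$ with $p^2\mid A$. Here $B\bmod p$ is nonzero and independent of $\sigma$. One has
\[ |jpz+t|^2=\frac pA\,Q_\sigma(j,t),\qquad Q_\sigma(j,t):=\frac Ap\,t^2-Bjt+Cp\,j^2\equiv-Bjt\pmod p. \]
Since ${\rm Im}(z)=c\sqrt{|d_K|}/2A$, this yields
\[ \mathcal A(y^\sigma,s)=\kappa(-B)^{-1}\Big(\frac{c\sqrt{|d_K|}}{2p}\Big)^s\sum_{(j,t)\neq(0,0)}\kappa\bigl(Q_\sigma(j,t)\bigr)Q_\sigma(j,t)^{-s}. \]
The form $Q_\sigma$ is primitive of discriminant $d_Kc^2$. Up to inversion, its class is the translate of $\sigma$ by a fixed class. As $\xi$ has conductor exactly $c$, the sum $\mathcal A(\cdot,1)[\xi]$ is a nonzero multiple of the value at $s=1$ of the $L$-function of the non-trivial Hecke character $\xi^{\pm1}\cdot(\kappa\circ{\rm N}_{K/\Q})$. This value is nonzero, so $u\neq0$. \end{proof}

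\begin{proof}[Proof of Theorem \ref{intro2}] By Proposition \ref{weight-zero}, $\mathcal Z_\xi$ is a nonzero element of $\cR$. So Proposition \ref{weight-two} applies to all but finitely many arithmetic primes of weight $2$. \end{proof}

\section{Selmer groups and $p$-adic heights} \label{low}

\subsection{Artin twists}

Let $\T^\dagger$ be a Galois-stable $\cR$-lattice in the representation $\rho$ attached to $f_\infty$. For an Artin representation $\tau$ of $\Gal(\bar\Q/\Q)$ over $L$, let $\widetilde H^1_f(\Q,\T^\dagger\otimes\tau)$ be Nekov\'a\v{r}'s extended Selmer group. Its rank does not depend on the lattice. For all but finitely many arithmetic primes $\p$ of even weight, that rank equals the dimension of the Bloch--Kato group $H^1_f(\Q,V_\p^\dagger\otimes\tau)$ (\cite[Ch.~12]{Ne}). Write $d^-(\tau)$ for the multiplicity of $-1$ as an eigenvalue of complex conjugation on $\tau$.

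\begin{theorem} \label{selmer}
Suppose that $\tau$ does not contain $\kappa^{-1}$. Suppose also that Leopoldt's conjecture at $p$ holds for a Galois number field $F$ through which $\tau$ and $\kappa$ factor. Then
\[ \rank_\cR\widetilde H^1_f(\Q,\T^\dagger\otimes\tau)\leq d^-(\kappa\otimes\tau)+\dim(\kappa\otimes\tau)^{D_N}. \]
\end{theorem}

\begin{proof} In the proof of Theorem \ref{family} we may rescale the basis so that $B=R$ and $C=\m$. This gives a stable lattice $T=R^2$, which we may take to be $\T^\dagger_\q$, and an exact sequence of $G$-modules
\[ 0\longrightarrow\kappa\longrightarrow T/\m T\longrightarrow\kappa^{-1}\epsilon\longrightarrow0. \]
The ordinary quotient $T^-$ of $T$ at $p$ reduces to the last term. Let $\Sigma$ consist of $N$, $p$, $\infty$ and the primes ramified in $F$, and let $G_\Sigma$ be the corresponding Galois group. The rank to be bounded is at most the rank of
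\[ \mathcal S:=\ker\bigl(H^1(G_\Sigma,T\otimes\tau)\longrightarrow H^1(D_p,T^-\otimes\tau)\bigr). \]
The target is torsion-free, because $H^0(D_p,\kappa^{-1}\epsilon\otimes\tau)=0$. Hence $\mathcal S/\m\mathcal S$ injects into $H^1(G_\Sigma,(T/\m T)\otimes\tau)$. We bound the image and the kernel of the resulting map
\[ \mathcal S/\m\mathcal S\longrightarrow H^1(G_\Sigma,\kappa^{-1}\epsilon\otimes\tau)=\bigl(\cO_{F,\Sigma}^\times\otimes\kappa^{-1}\otimes\tau\bigr)^{\Gal(F/\Q)}. \]

For $\ell\nmid Np$ the module $H^1(I_\ell,T\otimes\tau)=T(-1)\otimes\tau^{I_\ell}$ is free. It has no Frobenius invariants, by the Weil bounds at an arithmetic prime. So the classes in $\mathcal S$ are unramified at $\ell$. An element of the image therefore has valuation zero away from $N$, and is trivial in the completions above $p$. By Leopoldt's conjecture it is determined by its valuations above $N$. Since $\kappa^2$ is trivial on $D_N$, the image has dimension at most $\dim(\kappa\otimes\tau)^{D_N}$.

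The kernel has dimension at most that of $H^1(G_\Sigma,\kappa\otimes\tau)=\Hom_{\Gal(F/\Q)}(X,\kappa\otimes\tau)$, where $X$ is the Galois group of the compositum of all $\Z_p$-extensions of $F$. By class field theory and Leopoldt's conjecture, $X\otimes\Q_p$ is the sum of the trivial representation and the representation induced from the sign character of complex conjugation. (The latter is omitted if $F$ is totally real.) As $\kappa\otimes\tau$ has no invariants, this dimension is $d^-(\kappa\otimes\tau)$. \end{proof}

\begin{corollary} \label{ranks}
\begin{itemize}
\item[(a)] For $\chi$ as in Theorem \ref{intro1}, the rank of $\widetilde H^1_f(\Q,\T^\dagger\otimes\chi)$ is at most $n_\chi$.
\item[(b)] Let $K$ be an imaginary quadratic field in which $N$ splits, and let $\xi$ be a ring class character of conductor prime to $N$ with $\xi(\mathfrak N)\neq\nu$. Then $\widetilde H^1_f(K,\T^\dagger\otimes\xi)$ has rank at most one. Under the hypotheses of Theorem \ref{intro2} the rank is one.
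\end{itemize}
\end{corollary}

\begin{proof} Leopoldt's conjecture holds for abelian extensions of $\Q$ and of $K$ (\cite{Br}). Apply Theorem \ref{selmer} to $\tau=\chi$ and to $\tau={\rm Ind}_K^\Q\xi$. In the second case $\tau$ is irreducible or a sum of characters of order at most $2$, so it does not contain $\kappa^{-1}$. Moreover $d^-(\kappa\otimes\tau)=1$, and the eigenvalues of ${\rm Frob}_N$ on $\kappa\otimes\tau$ are $\nu\xi(\mathfrak N)^{\pm1}\neq1$. For the last assertion, the Heegner points of Section \ref{heegner} give nonzero Bloch--Kato classes at infinitely many $\p$. \end{proof}

\subsection{Heights}

\begin{corollary} \label{heights}
Let $\chi$ be as in Theorem \ref{intro1}, with $\chi^2=1$ and $\kappa\chi(N)=1$. For all but finitely many arithmetic primes $\p$ of even weight, $H^1_f(\Q,V_\p^\dagger\otimes\chi)$ is a line spanned by a Heegner class, and the canonical cyclotomic $p$-adic height pairing on it is non-degenerate. If such a $\p$ has weight $2$ then $L(f_\p^\dagger\otimes\chi,s)$ has a simple zero at $s=1$.
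\end{corollary}

\begin{proof} Put $g=f_\p^\dagger\otimes\chi$ and $k=k_\p$. After discarding finitely many $\p$ we may assume the following: $g$ is a principal series at $p$, so that it has no exceptional zero; $L_p(g,s)$ has a simple central zero, by Theorem \ref{intro1}; and the Bloch--Kato group has dimension at most one, by Corollary \ref{ranks}. The $p$-adic functional equation then shows that $g$ has root number $-1$.

By \cite{BFH} there is an imaginary quadratic field $K'$, with character $\epsilon'$, in which all primes dividing $NDp$ split and such that $L(g\otimes\epsilon',k/2)\neq0$. The cyclotomic $p$-adic $L$-function of $g$ over $K'$ equals $L_p(g,s)L_p(g\otimes\epsilon',s)$ up to a nowhere vanishing factor, so it has a simple central zero.

For a non-exceptional, potentially crystalline, nearly ordinary form and a field $K'$ of this kind, the $p$-adic Gross--Zagier formula states that the central derivative is a nonzero multiple of the height of the Heegner class in $H^1_f(K',V_\p^\dagger\otimes\chi)$. In this generality it is due to Disegni (\cite{Di}), extending work of Perrin-Riou and Nekov\'a\v{r}. So the Heegner class has nonzero height. By Kato's theorem (\cite[Theorem 14.2]{Ka}), $H^1_f(\Q,V_\p^\dagger\otimes\chi\epsilon')=0$, so the class is defined over $\Q$. In weight $2$ it comes from a non-torsion Heegner point, and the Gross--Zagier formula gives $L'(g,1)\neq0$. \end{proof}

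\begin{corollary} \label{eleven}
Consider the $5$-adic Hida family through $X_0(11)$, with $\kappa=\omega$. Let $K$ be any imaginary quadratic field of discriminant prime to $55$. Put $n=1$ if $11$ splits in $K$, and $n=0$ if $11$ is inert. Then, for all but finitely many arithmetic primes $\p$ of even weight, the cyclotomic $p$-adic $L$-function of $f_\p^\dagger$ over $K$ has order exactly $n$ at the centre, the group $H^1_f(K,V_\p^\dagger)$ has dimension $n$, and its cyclotomic height pairing is non-degenerate.
\end{corollary}

\begin{proof} Take $(N,p,\kappa)=(11,5,\omega)$. A specialization of $f_\infty$ at $r=1$ is an eigenform in $S_2(\Gamma_0(55))$ with $a_2\equiv3$ modulo a prime above $5$. The newforms of level $55$ have $a_2=1$ or $a_2=1\pm\sqrt2$. So this eigenform is old, and $f_\infty$ is the family through $X_0(11)$.

The curve $X_0(11)$ has good reduction at $5$ and nonzero central $L$-value, so $\cL_{\mathbf 1}^{[0]}\neq0$. Hence, for almost all $\p$, both $L$-functions of $f_\p^\dagger$ are nonzero at the centre, and $H^1_f(\Q,V_\p^\dagger)=0$ by Kato's theorem. If $\chi$ is the character of $K$ then $\omega\chi$ is even and $n_\chi=n$. Now apply Theorem \ref{intro1} and Corollaries \ref{ranks} and \ref{heights}. \end{proof}

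\end{document}
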